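# Invariant Gibbs dynamics of the two-dimensional dispersive Anderson model and their large torus limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the defocusing cubic Schrödinger equation with a spatial white noise potential on $\mathbb R^2$ at thermal equilibrium. The initial data are distributions which do not decay and have infinite mass on every open set. We show that every infinite-volume Gibbs state is preserved by a global flow. This flow is unique in a natural class of statistically translation invariant solutions, and it is the limit of the periodic Gibbs dynamics as the period tends to infinity. No smallness is assumed. The proof combines sharp moment bounds for the Anderson heat kernel and for the Gibbs measures with a bilinear estimate which brings the equation within reach of Osgood's uniqueness criterion.

## 1. Introduction

### 1.1. Dispersive Anderson model at equilibrium

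Let $\xi$ be a real spatial white noise on $\mathbb R^2$ and let $\lambda>0$. Our subject is the dispersive Anderson model (DAM)
$$i\partial_tu=\Delta u+\xi u-\lambda|u|^2u.\tag{1.1}$$

Debussche and Weber [DW] solved (1.1) on the torus, and Tzvetkov and Visciglia [TV] treated higher powers. Global solutions on the plane were constructed in [DMa, DLTV] and, in a weighted energy space, in [MZ]. Liu and Tzvetkov [LT] showed that solutions on the plane with decaying data are limits of periodic solutions, and they raised the corresponding problem for Gibbs data. In all these works the total mass is finite. Gibbs data instead describe the thermodynamic limit, in which a fixed positive temperature is maintained throughout space.

Without a potential, invariance of the Gibbs measure on $\mathbb T^2$ is due to Bourgain [B96], and to Deng, Nahmod and Yue [DNY] for higher powers. The large torus limit of Gibbs dynamics is known on the line [B00, BS]. On the plane, Barashkov and Laarne [BL] obtained weak solutions by compactness, without uniqueness.

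With a white noise potential, invariant measures have been obtained for the Schrödinger equation on the circle [DMo], and for wave and heat equations on $\mathbb T^2$ [BDZ, EMR]. See also [Li] for potentials of positive regularity on $\mathbb T^2$.

In this paper we construct the Gibbs dynamics of (1.1) on the whole plane and prove the large torus limit. Three difficulties occur together.

- Neither $\xi u$ nor $|u|^2u$ is classically defined.
- The operator $\Delta+\xi$ is unbounded in both directions, and the Gibbs field is large in its deep wells.
- The speed of propagation is infinite. The Gronwall argument of [B00, BS] needs a growth rate of about $\log N$ at frequency $N$, whereas the direct estimate in two dimensions gives $\log^2N$.

### 1.2. Setup and the main results

Let $L\in[1,\infty]$. We view objects on $\mathbb T^2_L=(\mathbb R/L\mathbb Z)^2$ as periodic objects on $\mathbb R^2$, and put $\mathbb T^2_\infty=\mathbb R^2$. Let $\xi_L$ be a white noise on $\mathbb T_L^2$. Fix $m_0\in\mathbb R$ and a smooth even probability density $\rho$ supported in $\{|x|<\frac14\}$. For $0<\varepsilon\le1$ set $\rho_\varepsilon=\varepsilon^{-2}\rho(\cdot/\varepsilon)$ and
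$$H=\Delta+\rho_\varepsilon*\xi_L-c_\varepsilon,\qquad c_\varepsilon=m_0+\int_0^1\big(e^{r\Delta}(\rho_\varepsilon*\rho_\varepsilon)\big)(0)\,dr .$$
This is the usual renormalization $c_\varepsilon=\frac1{2\pi}|\log\varepsilon|+O(1)$ of [HL, DW], with an arbitrary chemical potential $m_0$. Put $S_s=e^{sH}$. For small $s$ the kernel of $S_s$ converges as $\varepsilon\to0$ (Proposition 3.1). The limit defines $S_s$ for $\varepsilon=0$, which is the case of interest.

Let $Z$ be the complex Gaussian free field on $\mathbb T_L^2$ with covariance $(1-\Delta)^{-1}$. The renormalized nonlinearity is
$$F(u)=\lim_{N\to\infty}F_N(u),\qquad F_N(u)=\big(|P_{\le N}u|^2-2\,\mathbb E|P_{\le N}Z|^2\big)P_{\le N}u,$$
and the equation that we solve is
$$i\partial_tu=Hu-\lambda F(u).\tag{1.2}$$
Our phase space $\mathcal X$ is the separable Fréchet space defined by the norms
$$\sup_{N\ge1}N^{-\kappa}\|\langle x\rangle^{-\kappa}P_{\le N}f\|_{L^\infty},\qquad\kappa>0 .$$
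The noise takes values in $H^{-2}_{\rm loc}$.

For $L<\infty$ and $\varepsilon>0$, write $H=\Delta-1+U$. The Gibbs measure in the given environment is
$$\mu^\xi_{L,\varepsilon}(du)=\mathcal Z^{-1}\exp\Big(\int_{\mathbb T_L^2}U:\!|u|^2\!:-\frac\lambda2:\!|u|^4\!:\,dx\Big)\operatorname{Law}(Z)(du).\tag{1.3}$$
Let $\mu_{L,\varepsilon}$ be the joint law of $(\xi_L,u)$, where $u$ has conditional law (1.3) given $\xi_L$.

We write $(L_n,\varepsilon_n)\to(L,0)$ if $\varepsilon_n\to0$ and either $L_n=L$ for all $n$, or $L_n\to L=\infty$. A *Gibbs state* is one of the measures $\mu_{L,\varepsilon}$, or a weak limit of them along such a sequence. In the second case its parameters are $(L,0)$. Gibbs states exist for every $L\in[1,\infty]$ by Proposition 4.2. They disintegrate as $\mu=\mathbb P(d\xi)\mu^\xi(du)$.

A collection of random distributions is *homogeneous* if its joint law is invariant under spatial translations. Put $b_q=\sqrt{q\log q}$ for $q\ge2$. For a homogeneous function $h$, let $A_q(h)$ be the least $A\ge b_q$ such that
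$$\|h(0)\|_{L^q(\Omega)}\le A,\qquad \|h(y)-h(0)\|_{L^q(\Omega)}\le A^{3/2}|y|^{1/2}\quad(y\in\mathbb R^2).$$

**Definition 1.1.** A homogeneous distribution is *admissible* with constant $A_*$ if it has the law of $Z+h$, where $(Z,h)$ is homogeneous and $A_q(h)\le A_*b_q$ for all $q\ge2$.

A *homogeneous solution* of (1.2) is a homogeneous pair $(\xi_L,u)$ with $u\in C(\mathbb R;\mathcal X)$ such that $u(t)$ is admissible uniformly in $t$ and
$$iS[\phi]\big(u(t)-u(0)\big)=-\int_0^t\Big(S[\phi']u(t')+\lambda S[\phi]F(u(t'))\Big)dt'\tag{1.4}$$
for all $t$ and all $\phi\in C_c^\infty(0,s_0)$. Here $S[\phi]=\int\phi(s)S_s\,ds$ and $s_0>0$ is a small constant.

Since $HS[\phi]=-S[\phi']$, this is (1.2) tested against the kernel of $S[\phi]$. Lemmas 2.2 and 3.2 give a meaning to each term.

**Theorem 1.2.** *Let $\mu$ be any Gibbs state, in particular one with $L=\infty$ and $\varepsilon=0$. There is a Borel map $(\xi,u_0)\mapsto(\Phi^\xi_tu_0)_{t\in\mathbb R}\in C(\mathbb R;\mathcal X)$ with the following properties.*

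(i) *If $(\xi,u_0)$ has law $\mu$, then $u(t)=\Phi_t^\xi u_0$ is a homogeneous solution of (1.2) with $u(0)=u_0$.*

(ii) *Every homogeneous solution for which $(\xi,u(0))$ has law $\mu$ satisfies $u=\Phi^\xi u(0)$ almost surely.*

(iii) *For all $t,t'$ we have $\Phi_{t+t'}^\xi=\Phi^\xi_t\circ\Phi^\xi_{t'}$, $\mu$-almost everywhere. For almost every $\xi$, all the maps $\Phi_t^\xi$ preserve $\mu^\xi$.*

**Theorem 1.3.** *Let $(L_n,\varepsilon_n)\to(L,0)$, where $\varepsilon_n=0$ is allowed. Let $\mu_n$ be Gibbs states with parameters $(L_n,\varepsilon_n)$. Then $(\mu_n)$ is tight, and its limit points are Gibbs states with parameters $(L,0)$.*

*Suppose that $(\xi_n,u_{0,n})$ has law $\mu_n$ and converges in probability to $(\xi,u_0)$. Then the corresponding solutions from Theorem 1.2 converge in probability to $\Phi^\xi u_0$ in $C(\mathbb R;\mathcal X)$, locally uniformly in time.*

The case $L_n\to\infty$ is the large torus limit. The coupling of the data is arbitrary, and no rate of convergence is required. In particular, $\xi_n$ may be the periodization of $\xi$ used in [LT].

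We briefly describe the proof. The basic estimate says that, in $q$-th moments, $S_s$ differs from $e^{s\Delta}$ by a relative error $O(\sqrt{qs})$. The noise is therefore perturbative at all frequencies above $\sqrt q$. Together with the cubic damping in the Langevin equation, this shows that the Gibbs states are uniformly admissible.

For uniqueness, we cut two solutions off at frequency $N$ and take $q=\log N$. The truncated fields solve the equation up to an error which is polynomially small after averaging in time. The key estimate, Proposition 5.6, shows that their difference cannot remain concentrated where the field is large. It lowers the growth rate from $\log^2N$ to $\log N\log\log N$, which satisfies Osgood's condition.

**Remark 1.4.** We do not prove that the Gibbs state is unique. The theorems apply to each state, and data as in Theorem 1.3 exist along every convergent subsequence of $(\mu_n)$ by Skorokhod's theorem. Uniqueness of the dynamics is proved only in the class of Definition 1.1.

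**Remark 1.5.** The proofs are unchanged if $\xi$ is multiplied by any constant, including zero. They do not cover higher powers, for which the growth rate would violate Osgood's condition.

### 1.3. Notations

Fix a smooth radial function $0\le\varphi\le1$ with $\varphi=1$ on $\{|k|\le1\}$ and $\varphi=0$ on $\{|k|\ge2\}$. For real $N\ge1$ put $P_{\le N}=\varphi(D/N)$ and $P_N=P_{\le N}-P_{\le N/2}$. We write $\operatorname{avg}_I=|I|^{-1}\int_I\,dt$.

Implicit constants may depend on $\lambda,m_0,\rho$ and the admissibility constant. They do not depend on $L$, $\varepsilon$ or $q$ unless this is indicated.

### 1.4. Organization of the paper

Section 2 treats homogeneous fields and Wick powers. The heat kernel is studied in Section 3 and the Gibbs measures in Section 4. Section 5 proves uniqueness. The two theorems are deduced in Section 6.

## 2. Basic tools and preliminary lemmas

### 2.1. Homogeneous fields

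We realize homogeneous objects on their canonical probability space, on which translations act. A *field* is a translation covariant function of these objects. For a function-valued field put $\|f\|_q=\|f(0)\|_{L^q(\Omega)}$. Then
$$\|\psi*f\|_q\le\|\psi\|_{L^1}\|f\|_q,\qquad \mathbb E[\nabla f]=0 .$$
By the spectral theorem, Fourier multipliers act on fields in $L^2(\Omega)$. The group $e^{it\Delta}$ is unitary, and fields with disjoint spectra are orthogonal.

For a distribution-valued field and $M\ge1$, put
$$[f]_{q,M}=\sup_{N\ge M}(M/N)^{1/4}\|P_{\le N}f\|_q .$$
Comparable values of $M$ give equivalent norms. For a Schwartz function $\psi$ and $M'\ge M$ we have
$$\|\psi(D/M)f\|_q\lesssim[f]_{q,M}\lesssim\|f\|_q,\qquad[f]_{q,M'}\le(M'/M)^{1/4}[f]_{q,M}.\tag{2.1}$$

**Lemma 2.1.** *Let $\frac1q=\frac1{q_1}+\frac1{q_2}\le1$. If $\|g\|_{q_1}\le G$ and $\|g(\cdot+y)-g\|_{q_1}\le G(M|y|)^{3/8}$ for all $y$, then $[gf]_{q,M}\lesssim G[f]_{q_2,M}$.*

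*Proof.* For $N\ge M$ and $N'$ ranging over $32N,64N,\dots$, the Fourier supports give
$$P_{\le N}(gf)=P_{\le N}(gP_{\le16N}f)+\sum_{N'}P_{\le N}\big((g-P_{\le N'/16}g)P_{N'}f\big).$$
The first term is $O(G(N/M)^{1/4}[f]_{q_2,M})$. The term indexed by $N'$ is $O(G(M/N')^{1/8}[f]_{q_2,M})$. ∎

### 2.2. Wick powers

The spectral measure of $Z$ is $\langle k\rangle^{-2}d\mathfrak m(k)$. Here $\mathfrak m$ is normalized counting measure on $\frac{2\pi}L\mathbb Z^2$, or normalized Lebesgue measure if $L=\infty$. Uniformly in $L$, the $\mathfrak m$-measure of a set is bounded by a constant times the area of its unit neighborhood.

We use the hypercontractive bound $\|X\|_q\le q^{j/2}\|X\|_2$ in the Wiener chaos of order $j$.

**Lemma 2.2.** *Let $(Z,h)$ be homogeneous with $A_q=A_q(h)<\infty$ for all $q$, and let $u=Z+h$. Then $F(u)$ exists, and for $M\gtrsim A_{3q}$*
$$[F(u)-|h|^2h]_{q,M}\lesssim\sum_{j=1}^3A_{3q}^{3-j}\big(q\log(2+M)\big)^{j/2}.\tag{2.2}$$
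*Let $\psi$ be a real even Schwartz function with $\psi(0)=1$. Define $F_N^\psi$ like $F_N$, with $\psi(D/N)$ in place of $P_{\le N}$. For $2\le M\le N$,*
$$[F(u)-F^\psi_N(u)]_{q,M}\le C(q,A_{3q},\psi)\,(M/N)^{1/8}\log^2N.\tag{2.3}$$

*Proof.* Let $Z^{[j]}$ be a Wick monomial of degree $j\le3$ in $Z,\bar Z$. Let $Z_N^{[j]}$ be the same monomial in $\psi(D/N)Z$. We claim that
$$\|P_{\le M}Z^{[j]}\|_2^2\lesssim\log^j(2+M),\qquad\|P_{\le M}(Z^{[j]}-Z^{[j]}_N)\|_2^2\lesssim\min(1,M/N)^2\log^3(M+N).$$
The first quantity is controlled by the integral of $\prod_i\langle k_i\rangle^{-2}d\mathfrak m(k_i)$ over $|\pm k_1\pm\dots\pm k_j|\le2M$. The region $\max\langle k_i\rangle\sim N'$ contributes $O(\min(1,M/N')^2\log^{j-1}(2+N'))$. For the second quantity there is an extra factor $\min(1,N'/N)^2$. Summing over dyadic $N'$ proves the claim.

Now set
$$F(u)=\;:\!|Z|^2Z\!:+\,2h:\!|Z|^2\!:+\,\bar hZ^2+2|h|^2Z+h^2\bar Z+|h|^2h.\tag{2.4}$$
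Lemma 2.1 and hypercontractivity give (2.2).

The field $F_N^\psi(u)$ has the same expansion in $\psi(D/N)Z$ and $\psi(D/N)h$. Replacing $h$ by $\psi(D/N)h$ changes a monomial in $h$ by a field of size $O(N^{-1/2})$ whose increments are $O(|y|^{1/2})$. These increments are therefore also $O(N^{-1/8}|y|^{3/8})$. Lemma 2.1 and the claim give (2.3). ∎

In particular, every admissible $u$ satisfies
$$[u]_{q,M}^3+[F(u)]_{q,M}\lesssim(q\log M)^{3/2}\qquad(M\ge q\ge2).\tag{2.5}$$

## 3. Moments and convergence of the Anderson heat kernel

### 3.1. The kernel

Write $S_sf(0)=\int\Gamma_s(y)f(y)\,dy$, and let $\Gamma_s^0$ be the kernel of $e^{s\Delta}$. We use the relation between $\Gamma_s$ and intersection local times, as in [GX, GH], and the dyadic decomposition of Varadhan and Le Gall [LG].

**Proposition 3.1.** *There is $c>0$ such that, for $q\ge2$ and $0<s\le c/q$,*
$$\|\Gamma_s(y)-\Gamma^0_s(y)\|_{L^q(\Omega)}\lesssim\sqrt{qs}\;\Gamma^0_{2s}(y).\tag{3.1}$$
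*For each $L$, the kernel $\Gamma_s^{L,\varepsilon}(y)$ converges in $L^q$ as $\varepsilon\to0$. If $\xi_L$ agrees with $\xi_\infty$ on $[-\frac L2,\frac L2)^2$, then $\Gamma_s^{L,\varepsilon}(y)-\Gamma_s^{\infty,\varepsilon}(y)\to0$ in $L^q$ as $L\to\infty$, uniformly in $\varepsilon$.*

*Proof.* Let $Q\ge0$ be the covariance of $\rho_\varepsilon*\xi_L$. For paths $B,B'$ put
$$\gamma=\iint_{0<r<r'<s}Q(B_{r'}-B_r)\,dr\,dr'-c_\varepsilon s,\qquad\alpha=\int_0^s\!\!\int_0^sQ(B_r-B'_{r'})\,dr\,dr' .$$
Define $\gamma'$ from $B'$ in the same way.

*Step 1: Brownian motions.* Let $B,B'$ be independent with generator $\Delta$ and arbitrary starting points. For $\beta\ge1$, the Green function $G_\beta$ of $\beta-\Delta$ on $\mathbb T_L^2$ satisfies $\|G_\beta\|_{L^2}^2\lesssim1/\beta$.

By Kac's moment formula, the $n$-point density of the occupation measure of $B$ on $[0,s]$ is at most
$$e^{\beta s}\sum_{\pi}\prod_{i=1}^nG_\beta(x_{\pi(i)}-x_{\pi(i-1)}),\qquad x_{\pi(0)}=B_0,$$
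where $\pi$ runs over permutations. The Cauchy–Schwarz and Young inequalities give $\mathbb E\alpha^n\le e^{2\beta s}(n!)^2(C/\beta)^n$. Taking $\beta=n/s$, we obtain $\|\alpha\|_{\psi_1}\lesssim s$, where $\|\cdot\|_{\psi_1}$ is the exponential Orlicz norm.

The triangle $\{0<r<r'<s\}$ is a union of dyadic squares. At level $l\ge1$ there are $2^{l-1}$ squares of side $2^{-l}s$, and they contribute independent variables of type $\alpha$. By Bernstein's inequality, their centered sum has $\psi_1$ norm $O(2^{-l/2}s)$. Hence $\|\gamma-\mathbb E\gamma\|_{\psi_1}\lesssim s$. Moreover,
$$\mathbb E\gamma=-\int_0^1\min(r,s)\big(e^{r\Delta}(\rho_\varepsilon*\rho_\varepsilon)\big)(0)\,dr+O(s)=O(s|\log s|).$$
The term $O(s)$ comes from $m_0$ and from the nonzero periodic images in $Q$. By dominated convergence, $\mathbb E\gamma$ converges as $\varepsilon\to0$.

The intersection local time of two planar Brownian motions is continuous and compactly supported in the displacement variable [GHR]. Thus $\alpha$ converges almost surely as $\varepsilon\to0$. The levels $l$ are uniformly summable, so $\gamma$ converges in probability. The statements about $\alpha$ also hold when $Q$ is the cross covariance of two different mollifications.

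*Step 2: bridges.* Now let $B,B'$ be independent bridges from $0$ to $y$ in time $s$. Restrict a bridge to $[0,\frac{2s}3]$, to $[\frac s3,s]$, or to $[0,\frac s3]\cup[\frac{2s}3,s]$. In each case it has density at most $3e^{|y|^2/4s}$ with respect to Brownian motions issued from the endpoints.

Write $\gamma$ as the sum of its versions on $[0,\frac{2s}3]$ and $[\frac s3,s]$, minus its version on $[\frac s3,\frac{2s}3]$, plus the integral over $[0,\frac s3]\times[\frac{2s}3,s]$. Split $\alpha$ into four terms by halving both time intervals. Step 1 applies to each term. For some small $c_1>0$, Hölder's and Jensen's inequalities give
$$\mathbb E\exp\Big(\frac{c_1}s\big(|\gamma-e_s|+|\gamma'-e_s|+\alpha\big)\Big)\lesssim e^{|y|^2/8s},\tag{3.2}$$
where $e_s=O(s|\log s|)$ is deterministic. Convergence in probability also transfers to bridges.

*Step 3: conclusion.* By the Feynman–Kac formula, $\Gamma_s(y)=\Gamma^0_s(y)X$, where
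$$X=\mathbb E_B\Big[e^\gamma:\!\exp\int_0^s(\rho_\varepsilon*\xi_L)(B_r)\,dr\!:\Big].$$
By (3.2), $|\mathbb EX-1|\lesssim s|\log s|\,e^{|y|^2/8s}$. Nelson's hypercontractivity theorem and (3.2) give
$$\|X-\mathbb EX\|_q^2\le\mathbb E_{B,B'}\big[e^{\gamma+\gamma'}(e^{(q-1)\alpha}-1)\big]\lesssim qs\,e^{|y|^2/8s}.$$
This proves (3.1).

The expectation of the product of two versions of $X$, with different mollifications, is $\mathbb E_{B,B'}e^{\gamma+\gamma'+\alpha}$. It converges by Step 2 and uniform integrability. Hence $X$ is Cauchy in $L^2$ as $\varepsilon\to0$.

Paths staying in $\{|x|<L/4\}$ make the same contribution for $\xi_L$ and $\xi_\infty$. By (3.2), the contribution of the remaining paths tends to zero in $L^2$, uniformly in $\varepsilon$. Interpolation with (3.1) in $L^{2q}$ gives both limits in $L^q$, after decreasing $c$. ∎

### 3.2. Action on homogeneous fields

The fields in the next two lemmas may depend on the noise in any way.

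**Lemma 3.2.** *Let $q\ge2$, $\frac1p=\frac1{\tilde p}+\frac1q\le1$ and $0<s\le c/q$, with $c$ small. Then*
$$\|(S_s-e^{s\Delta})f\|_p\lesssim\sqrt{qs}\,[f]_{\tilde p,s^{-1/2}}.$$

*Proof.* Minkowski's and Hölder's inequalities and (3.1) give the bound with $\|f\|_{\tilde p}$ on the right. This handles $P_{\le s^{-1/2}}f$. For $N=2^js^{-1/2}$ with $j\ge1$, put $s'=2^{-j}s$ and write
$$(S_s-e^{s\Delta})P_Nf=S_{s-s'}(S_{s'}-e^{s'\Delta})P_Nf+(S_{s-s'}-e^{(s-s')\Delta})e^{s'\Delta}P_Nf .$$
Use (3.1) with exponent $2q$, and note that $s'N^2=2^j$. Both terms are then $O(\sqrt{qs}\,2^{-j/2}\|P_Nf\|_{\tilde p})$. Since $\|P_Nf\|_{\tilde p}\lesssim2^{j/4}[f]_{\tilde p,s^{-1/2}}$, we may sum over $j$. ∎

The semigroup property used here holds for $\varepsilon>0$ and passes to $\varepsilon=0$ by Proposition 3.1. So does the identity $\mathbb E[S_sf\,\bar g]=\mathbb E[f\,\overline{S_sg}]$, which follows from homogeneity and the symmetry of the kernel.

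Fix $0\le\phi\in C_c^\infty(1,2)$ with integral one. Put $\phi_M(s)=M^2\phi(M^2s)$ and
$$R_M=S[\phi_M],\qquad R_M'=-S[\phi_M'],\qquad R_M^0=r(D/M),\qquad r(k)=\int\phi(s)e^{-s|k|^2}ds .$$
Formally $R_M'=HR_M$. The semigroup property and symmetry give
$$R_MR_N'=R_M'R_N,\qquad \mathbb E\big[R_N'f\,\overline{R_Nf}\big]\in\mathbb R.\tag{3.3}$$

A homogeneous solution satisfies $i\partial_tR_Mu=R_M'u-\lambda R_MF(u)$. By Lemmas 2.2 and 3.2, the right side is continuous in time with values in $L^q$ when $M\gg\sqrt q$.

We now modify $P_{\le M}f$ so that it almost solves the free equation. Define
$$f^M=P_{\le M}(R_M^0)^{-1}R_Mf .$$

**Lemma 3.3.** *Let the exponents be as in Lemma 3.2 and let $M\gg\sqrt q$. If $i\partial_tR_Mf=R_M'f+R_Mg$, then*
$$\|f^M-P_{\le M}f\|_p\lesssim\frac{\sqrt q}M[f]_{\tilde p,M},\qquad\|(i\partial_t-\Delta)f^M\|_p\lesssim\sqrt qM[f]_{\tilde p,M}+[g]_{\tilde p,M}.$$

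*Proof.* The kernel of $B=P_{\le M}(R_M^0)^{-1}$ is bounded in $L^1$. We have $f^M-P_{\le M}f=B(R_M-R_M^0)f$ and
$$(i\partial_t-\Delta)f^M=B(R_M'-\Delta R_M^0)f-\Delta B(R_M-R_M^0)f+BR_Mg .$$
Since $\Delta R_M^0=-\int\phi_M'(s)e^{s\Delta}ds$, Lemma 3.2 and (2.1) bound each term. ∎

## 4. Uniform bounds for the Gibbs measures

In this section $L<\infty$ and $\varepsilon>0$.

### 4.1. Stationary processes with a mollified potential

The following lemma uses the standard compactness method; compare [BTT, OT]. Its constants depend on $L$ and $\varepsilon$.

**Lemma 4.1.** (i) *There is a homogeneous pair $(\xi_L,u)$ with $u\in C(\mathbb R;\mathcal X)$ which solves (1.2) in distributions, and for which $(\xi_L,u(t))$ has law $\mu_{L,\varepsilon}$ for every $t$.*

(ii) *There is a homogeneous and time-stationary triple $(\xi_L,u,Z)$ such that $(\xi_L,u(t))$ has law $\mu_{L,\varepsilon}$, $Z(t)$ is a free field, and*
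$$\partial_tu=Hu-\lambda F(u)+\sqrt2\,\zeta,\qquad\partial_tZ=(\Delta-1)Z+\sqrt2\,\zeta.\tag{4.1}$$
*Here $\zeta$ is a complex space-time white noise on $\mathbb R\times\mathbb T_L^2$, independent of $\xi_L$. Moreover, $A_q(u(t)-Z(t))\le C_{L,\varepsilon}q^2$.*

*Proof.* Let $-\mathcal V_n$ be the exponent in (1.3) evaluated at $P_{\le n}u$, and put $U_*=1+\|U\|_{L^\infty}$. For $n'\ge n$ we have
$$\mathcal V_n\ge-C(\log n+U_*)^2,\qquad\|\mathcal V_n-\mathcal V_{n'}\|_{L^2(\operatorname{Law}Z)}\le CU_*n^{-1/2}.$$
The normalizing constants are at least one by Jensen's inequality. Nelson's argument therefore shows that the normalized densities $D_n$ converge in $L^2(\operatorname{Law}Z)$ and that $\log\|D_n\|_{L^2}\le CU_*^2$.

Let $X$ be a polynomial of degree at most three in $u$. Apply Cauchy–Schwarz and hypercontractivity to its moment of order $q+U_*^2$. This gives
$$\|X\|_{L^q(D_n\operatorname{Law}Z)}\le C(q+U_*^2)^{3/2}\|X\|_{L^2(\operatorname{Law}Z)}.\tag{4.2}$$
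Put $\mathcal N_n(u)=P_{\le n}(UP_{\le n}u-\lambda F_n(u))$. Since $U_*$ has Gaussian tails, (4.2) gives, under the truncated joint law,
$$\|P_{\le M}u\|_q+\|P_{\le M}\mathcal N_n(u)\|_q\le Cq^2\log^2(2M).\tag{4.3}$$
By (4.2) and Lemma 2.2 with $h=0$, the field $P_{\le M}(\mathcal N_n(u)-Uu+\lambda F_N(u))$ tends to zero in $L^2$ as $n\ge N\to\infty$.

Replace $Hu-\lambda F(u)$ by $(\Delta-1)u+\mathcal N_n(u)$ in (1.2) and (4.1). On the modes $|k|\le2n$ we obtain a Hamiltonian system with conserved mass and a gradient diffusion, respectively. The remaining modes evolve linearly. Both dynamics are global and preserve $D_n\operatorname{Law}Z$. Their stationary versions are homogeneous jointly with $\xi_L$.

In the second case let $Z$ be the stationary solution of its equation. Then
$$h(t)=u(t)-Z(t)=\int_0^\infty e^{s(\Delta-1)}\mathcal N_n(u(t-s))\,ds,$$
so (4.3) gives $\|h\|_q+\|\nabla h\|_q\le Cq^2$.

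In both cases, for $|t-t'|\le1$,
$$\|P_{\le M}(u(t)-u(t'))\|_q\le C_q\min\big(M^3|t-t'|^{1/2},\log^2(2M)\big).$$
Kolmogorov's criterion and the Besov embedding give tightness in $C(\mathbb R;\mathcal X)$. The map $F_N$ is continuous on $\mathcal X$, so the approximation of $\mathcal N_n$ above lets us pass to the limit in the equations. ∎

### 4.2. Admissibility

We use the decomposition of Da Prato and Debussche [DD] and the damping effect of the cubic term, as in [MW]. Choosing the scale according to the size of the solution is an idea from [MoW]. We carry it out at the level of moments.

**Proposition 4.2.** *Under $\mu_{L,\varepsilon}$ the field $u$ is admissible, with a constant independent of $L$ and $\varepsilon$. Consequently, these measures form a tight family.*

*Proof.* Take the process in (4.1), and let $h=u-Z$ and $A_q=A_q(h(0))$. Fix $q$ and put
$$A=A_{18q},\qquad\beta=b_{18q}/A .$$
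Assume first that $\beta$ is smaller than a suitable constant. Since $q\log(2+A)\lesssim\beta^{3/2}A^2$, Lemma 2.2 gives
$$[Z]_{6q,A}+[u]_{6q,A}\lesssim A,\qquad[F(u)]_{6q,A}\lesssim A^3,\qquad[F(u)-|h|^2h]_{6q,A}\lesssim\beta^{3/4}A^3.\tag{4.4}$$

*Step 1: a short-time formula.* Let $T=\theta A^{-2}$ with $0<\theta\le1$, so that $\sqrt{qT}\le\beta\theta^{1/2}$. Write the Duhamel formula for $u$ with $S_s$ and that for $Z$ with $e^{s\Delta}$. Subtracting them gives
$$h(0)=e^{T\Delta}h(-T)-\lambda\int_0^Te^{s\Delta}(|h|^2h)(-s)\,ds+\mathcal R,\tag{4.5}$$
where the arguments denote times and
$$\begin{aligned}\mathcal R={}&(S_T-e^{T\Delta})u(-T)-\lambda\int_0^T(S_s-e^{s\Delta})F(u(-s))\,ds-\lambda\int_0^Te^{s\Delta}(F(u)-|h|^2h)(-s)\,ds\\&+\int_0^Te^{s\Delta}Z(-s)\,ds+\sqrt2\int_0^T(S_s-e^{s\Delta})\zeta(-s)\,ds .\end{aligned}$$

By Lemma 3.2, (2.1) and (4.4), the $L^{3q}$ norms of the first four terms are bounded by constants times
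$$\beta\theta^{3/8}A,\qquad\beta\theta A,\qquad\beta^{3/4}\theta^{7/8}A,\qquad\theta^{7/8}A^{-1}.$$
The last term is Gaussian conditionally on $\xi_L$. By (3.1), its norm is at most $C\sqrt q\,(\int_0^Tqs\cdot s^{-1}ds)^{1/2}\lesssim\beta^2\theta^{1/2}A$. Thus
$$\|\mathcal R\|_{3q}\lesssim\beta^{3/4}\theta^{3/8}A.\tag{4.6}$$

*Step 2: the size of $h$.* From (4.5), (4.6) and the definition of $A$, we get $\|h(0)-h(-s)\|_{3q}\lesssim\theta^{1/4}A$ for $s\le T$. Insert this bound and the spatial Hölder bound into the cubic term of (4.5). We obtain
$$\big\|(h+\lambda T|h|^2h)(0)\big\|_q\le\|h(-T)\|_q+C(\theta^{5/4}+\beta^{3/4})A .$$
Pairing with $|h|^{q-2}\bar h$ shows that the left side is at least $\|h\|_q+\lambda T\|h\|_q^3$. By stationarity the linear terms cancel. Choosing $\theta=\beta^{3/5}$ gives
$$\|h\|_q\lesssim\beta^{1/20}A.\tag{4.7}$$

*Step 3: the increments of $h$.* Let $d=A|y|\le1$ and use (4.5) with $\theta=d^{3/2}$. Since $\|\nabla e^{T\Delta}h\|_q\lesssim\theta^{-1/4}A^2$, we find
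$$\|h(\cdot+y)-h\|_q\lesssim(d\theta^{-1/4}+\theta+\theta^{3/8})A\lesssim d^{9/16}A .$$
Interpolation with (4.7) gives $\|h(\cdot+y)-h\|_q\lesssim\beta^{1/180}A^{3/2}|y|^{1/2}$. For $d\ge1$ this follows directly from (4.7). Therefore $A_q\lesssim\beta^{1/270}A$.

*Step 4: iteration.* With $x_q=A_q/b_q$, we have proved
$$x_q\le Cx_{18q}^{269/270},$$
with $C$ independent of $q,L,\varepsilon$. If $\beta$ is not small, the same inequality follows from $A_q\le A_{18q}$.

Iterate this inequality. By Lemma 4.1, $\log x_{18^jq}$ grows at most linearly in $j$, so its contribution disappears as $j\to\infty$. Hence $x_q\le C^{270}$. Tightness follows from (2.5) and the Besov embedding. ∎

## 5. Uniqueness of homogeneous solutions

**Proposition 5.1.** *Let $(\xi_L,u,v)$ be homogeneous, where $u$ and $v$ are homogeneous solutions of (1.2). If $u(0)=v(0)$, then $u=v$.*

Below we use the decomposition $u(t)=Z+h$ only to estimate functionals of a single field $u(t)$. No relation is needed between the decompositions at different times, or between those of $u$ and $v$.

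### 5.1. The truncated difference

Let $N$ be large and put
$$q=\log N,\qquad J=q^8,\qquad K=J^9,\qquad\frac1{p_i}=\frac12-\frac iq\quad(i=1,2,3).$$
Since $N^{1/q}=e$, interpolation gives
$$\|f\|_{p_3}\lesssim\|f\|_2+N^{-1}\qquad\text{whenever }\|f\|_4\le N.\tag{5.1}$$

Define
$$a=R_N^0u,\qquad\tilde a=R_N^0v,\qquad z=a-\tilde a,\qquad w=R_N(u-v),\qquad\mathcal E(u)=R_N^0F(u)-F_N^r(u).$$
By Lemma 3.2 and (2.5), $\|w-z\|_4\le N^{-1/2}$. Furthermore $i\partial_tw=R_N'(u-v)+g$, where
$$g=-\lambda\big(F_N^r(u)-F_N^r(v)\big)-\lambda\big(\mathcal E(u)-\mathcal E(v)\big)+O_{L^4}(N^{-1/2}).\tag{5.2}$$

The symbol of $R_N^0-1$ vanishes to second order at the origin. Hence (2.3) and (2.5) give
$$\|\mathcal E(u)\|_4\lesssim q^2,\qquad[\mathcal E(u)]_{4,M}\lesssim(M/N)^{1/8}q^2\quad(M\ge2).\tag{5.3}$$

For a time interval $I$, put
$$Y=\sup_{t\in I}\|z(t)\|_2+N^{-1/10}.$$

**Lemma 5.2.** *For $M\ge K$ and $t\in I$,*
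$$\|w^M-P_{\le M}z\|_{p_1}\lesssim qY/K,\qquad\|(i\partial_t-\Delta)w^M\|_{p_1}\lesssim qMY .$$

*Proof.* By (5.1), $\|z\|_{p_3}+\|w\|_{p_3}\lesssim Y$. We also have
$$|F_N^r(u)-F_N^r(v)|\lesssim(|a|^2+|\tilde a|^2+q)|z|,\qquad\|a\|_{2q}+\|\tilde a\|_{2q}\lesssim q .$$
Thus (5.2) and (5.3) give $[g]_{p_2,M}\lesssim q^2Y+(M/N)^{1/8}q^2\lesssim qMY$. By (3.3) we may apply Lemma 3.3 to $w$. ∎

### 5.2. Time averaging of the truncation error

Set $\delta=10^{-3}$.

**Lemma 5.3.** *If $|I|\le1$, then $\big|\int_I\mathbb E[\mathcal E(u)\bar z]\,dt\big|\lesssim N^{-\delta}$. The same holds for $\mathcal E(v)$.*

*Proof.* Let $\eta=1/100$, $N'=N^{1+\eta}$ and $\tau=N^{-2+8\eta}$. Write $u'=P_{\le N'}u$, and similarly for other fields. Define
$$\mathcal E'(f)=R_N^0\big((|f|^2-2\mathbb E|Z'|^2)f\big)-\big(|R_N^0f|^2-2\mathbb E|R_N^0Z'|^2\big)R_N^0f .$$
By (2.3) and the rapid decay of $r$, we have $\|\mathcal E(u)-\mathcal E'(u')\|_2\lesssim N^{-\eta/8}q^2$.

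For $|t|\le\tau$, the kernel $\mathcal K_t$ of $e^{it\Delta}P_{\le8N'}$ satisfies
$$\int\mathcal K_t=1,\qquad\|\mathcal K_t\|_{L^1}\lesssim N^{10\eta},\qquad\int|\mathcal K_t(y)||y|^{1/2}dy\lesssim N^{10\eta}(\tau N')^{1/2}\le N^{-1/3}.\tag{5.4}$$
Apply Lemma 3.3 with fixed exponents, together with Duhamel's formula. For $0\le t\le\tau$ this gives
$$\|u'(t_0+t)-e^{-it\Delta}u'(t_0)\|_6+\|z(t_0+t)-e^{-it\Delta}z(t_0)\|_6\lesssim N^{-1/2}.$$

Divide $I$ into intervals of length $\tau$; the leftover interval is negligible. Since $\|z\|_2\lesssim\sqrt q$, it suffices to prove that every admissible $u$ satisfies
$$\Big\|\frac1\tau\int_0^\tau e^{it\Delta}\mathcal E'(e^{-it\Delta}u')\,dt\Big\|_2\lesssim N^{-\eta}q^2.\tag{5.5}$$

Write $u=Z+h$ and expand as in (2.4). By (5.4) and the Hölder bound on $h$, each of the following operations costs $O(N^{-1/4})$ in $L^2$:

- replacing $e^{-it\Delta}h'$ by $h'$;
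- moving factors $h'$ outside $R_N^0$;
- moving factors $h'$ outside $e^{it\Delta}$.

After these operations, the terms of degree zero and one in $Z$ cancel. What remains has the form $X_3+2h'X_{11}+\bar h'X_{20}$, where $X_3$ lies in the third Wiener chaos and $X_{11},X_{20}$ lie in the second.

The symbol of $X_3$ is bounded by a constant times $|\sigma|\min(1,|\tau\omega|^{-1})$, where
$$\sigma=r\Big(\frac{k_1-k_2+k_3}N\Big)-\prod_{i=1}^3r\Big(\frac{k_i}N\Big),\qquad\omega=2(k_1-k_2)\cdot(k_3-k_2).$$
The symbols of $X_{11}$ and $X_{20}$ are obtained by setting $k_3=0$ and $k_2=0$, respectively.

Let $\nu$ be the sum of the Dirac mass at $0$ and $\mathbf 1_{|k|\le2N'}\langle k\rangle^{-2}d\mathfrak m$. Its total mass is $O(q)$. By Hölder's inequality and hypercontractivity, (5.5) follows from
$$\int|\sigma|^2\min(1,|\tau\omega|^{-2})\,d\nu^{\otimes3}\lesssim N^{-2\eta}q^3.\tag{5.6}$$

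Call $k_i$ large if $|k_i|>N^{1-\eta}$. On this set $\nu\le N^{-2+2\eta}\mathfrak m$. If at most one variable is large, then $|\sigma|\lesssim N^{-\eta}$, which is enough. Assume therefore that at least two are large.

The set where $|k_1-k_2|\le N^{1-2\eta}$ has measure $O(N^{-2\eta}q^2)$, since one of $k_1,k_2$ is large. The same holds for $k_3-k_2$.

Outside these two sets, assume by symmetry that $k_1$ is large. The condition $|\omega|\le N^{2-7\eta}$ confines $k_1$ to a strip of width $O(N^{1-5\eta})$ and length $O(N')$. This again has measure $O(N^{-2\eta}q^2)$. Everywhere else $|\tau\omega|\ge N^\eta$. This proves (5.6). ∎

### 5.3. The bilinear estimate

In this subsection $q^{-2}\le|I|\le1$. We decompose frequencies into blocks of ratio $J$:
$$a_{\le j}=P_{\le J^j}a,\qquad a_9=a_{\le9},\qquad a_j=a_{\le j}-a_{\le j-1}\quad(j\ge10).$$
We do the same for $z$. Let $n$ be the least integer with $J^n\ge N^2$, so that $n\lesssim q/\log q$.

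We first treat interactions in which $z$ has comparable or lower frequency. The large values of $a_j$ are sparse, and dispersion prevents $z$ from staying on them. As in [BGT], we work on time intervals adapted to the frequency.

**Lemma 5.4.** *Let $10\le j\le n$, and let $f=z_{j'}$ or $f=z_{\le j'}$ with $9\le j'\le j+1$. Then*
$$\operatorname{avg}_I\|a_jf\|_2^2\lesssim(\log q)^2\operatorname{avg}_I\|f\|_2^2+q^{-2}Y^2.$$

*Proof.* Put $M=J^j$, $\tau=J^4M^{-2}$, $\ell=J^5/M$ and $G=(|a_j|-C_0\log q)_+$. It suffices to bound $\operatorname{avg}_I\|Gf\|_2^2$ by $Cq^{-2}Y^2$.

At a fixed time, write $a_j=Z_j+h_j$. The variance of $Z_j$ is $O(\log q)$. Let $X$ be the $L^2$ norm of $(|Z_j|-C_0\log q)_+$ on a ball of radius $2\ell$. For $C_0$ large, the Gaussian tail bound gives $\mathbb EX^2\le M^{-2}$.

Moreover, $X$ is a Lipschitz function of the white noise $(1-\Delta)^{1/2}Z$, with constant $O(J/M)$. Gaussian concentration gives $\|X\|_{L^q(\Omega)}\lesssim\sqrt qJ/M$. The contribution of $h_j$ on the same ball is at most $C\ell\|h_j\|_q\lesssim\ell qK^{-1/2}\le J/M$.

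Call a point $x$ good if
$$G(x)\le Cq,\qquad\int_{B(x,2\ell)}G^2\le\Lambda:=CqJ^2M^{-2}.$$
By Markov's inequality, for $C$ large a given point is good with probability at least $1-N^{-40}$.

Let $G_*$ be the restriction of $G$ to the good points. Hölder's inequality gives $\|(G-G_*)f\|_2\le N^{-1}$. In addition, the following bounds hold for every realization:
$$G_*\le Cq,\qquad\int_{B(y,\ell)}G_*^2\le\Lambda\quad\text{for all }y.\tag{5.7}$$

For $|t|\le2\tau$, the kernel of $e^{-it\Delta}P^2_{\le2JM}$ is $O(|t|^{-1}\langle y/\ell\rangle^{-3})$. This follows from the dispersive estimate and nonstationary phase. Schur's test, which is valid for fields by homogeneity, and (5.7) give
$$\big\|G_*(t)e^{-i(t-t')\Delta}P^2_{\le2JM}G_*(t')\big\|_{L^2(\Omega)\to L^2(\Omega)}\lesssim\min\Big(q^2,\frac\Lambda{|t-t'|}\Big)\le\frac{q\Lambda^{1/2}}{|t-t'|^{1/2}}.$$

Partition $I$ into intervals $I'$ with lengths in $[\tau,2\tau]$. If $t_0\in I'$, the $TT^*$ argument yields
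$$\operatorname{avg}_{I'}\|G_*(t)e^{-i(t-t_0)\Delta}f(t_0)\|_2^2\lesssim q(\Lambda/\tau)^{1/2}Y^2\lesssim q^{-6}Y^2.$$
Finally, Lemma 5.2 at frequency $2JM$ gives, for $t\in I'$,
$$\|f(t)-e^{-i(t-t_0)\Delta}f(t_0)\|_2\lesssim(q/K+qJM\tau)Y\lesssim qJ^{-4}Y .$$
Since $G_*\le Cq$, this error is acceptable. ∎

When $z$ has much higher frequency, it travels along nearly straight lines and sees only averages of $|a|^2$ along them.

**Lemma 5.5.** *For $11\le j\le n$,*
$$\operatorname{avg}_I\|a_{\le j-2}z_j\|_2^2\lesssim q\log q\;\operatorname{avg}_I\|z_j\|_2^2+q^{-2}Y^2.$$

*Proof.* Put $M=J^{j-2}\ge K$. Split $z_j$ smoothly into $O(J^4)$ pieces $z_Q=\chi_Q(D)z$ with spectra in squares of side $M$. Their centers satisfy $|k_Q|\gtrsim JM$.

The products $a_{\le j-2}z_Q$ have boundedly overlapping spectra, and $\sum_Q\|z_Q\|_2^2\lesssim\|z_j\|_2^2$. It is therefore enough to prove the estimate for one $z_Q$, with error $J^{-5}Y^2$.

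Set $a^\sharp=R_N^0u^M$ and $f=\chi_Q(D)w^{2J^2M}$. Lemma 3.3, (2.5) and Lemma 5.2 give
$$\begin{gathered}\|a^\sharp\|_{2q}\lesssim q,\qquad\|a^\sharp-a_{\le j-2}\|_{2q}\lesssim q^2/K,\qquad\|(i\partial_t-\Delta)a^\sharp\|_{2q}\lesssim q^2M,\\ \|f-z_Q\|_{p_1}\lesssim qY/K,\qquad\|(i\partial_t-\Delta)f\|_{p_1}\lesssim qJ^2MY .\end{gathered}\tag{5.8}$$
Let $V=|a^\sharp|^2$. By (5.1) and (5.8), it suffices to show that
$$\operatorname{avg}_I\mathbb E[V|f|^2]\lesssim q\log q\;\operatorname{avg}_I\|f\|_{p_1}^2+J^{-5}Y^2.\tag{5.9}$$

*Step 1: averaging along rays.* Let $e=k_Q/|k_Q|$. Write $V=P_{\le K}V+\sum_\kappa P_\kappa V$, where $\kappa=2^lK\le8M$ and $l\ge1$. There are $O(q)$ values of $\kappa$. With $\ell_\kappa=q^4/\kappa$, define
$$T_\kappa V=\frac1{\ell_\kappa}\int_0^{\ell_\kappa}P_\kappa V(\cdot+se)\,ds,\qquad\Psi=-\sum_\kappa\int_0^{\ell_\kappa}\Big(1-\frac s{\ell_\kappa}\Big)P_\kappa V(\cdot+se)\,ds .$$
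Then $V-e\cdot\nabla\Psi=P_{\le K}V+\sum_\kappa T_\kappa V$. We claim that
$$\|V-e\cdot\nabla\Psi\|_q\lesssim q\log q.\tag{5.10}$$
By (5.8), in proving this we may replace $V$ by $|a_{\le j-2}|^2$. Write $a_{\le j-2}=\tilde Z+\tilde h$.

Let $\vartheta$ be the absolute value of the kernel of $P_{\le K}$. The covariance of $\tilde Z$ is that of $Z$ convolved with a kernel of bounded $L^1$ norm. Since the covariance of $Z$ has only logarithmic singularities, $\vartheta*|\tilde Z|^2$ has standard deviation $O(\log K)$. Its mean is $O(q)$. Hence
$$\big\|P_{\le K}|\tilde Z+\tilde h|^2\big\|_q\lesssim q+q\log K+b_q^2\lesssim q\log q .$$

The operator $T_\kappa$ annihilates constants. Its kernel is bounded in $L^1$, and its absolute moment of order $\frac12$ is $O(\ell_\kappa^{1/2})$. Therefore
$$T_\kappa|\tilde Z+\tilde h|^2=T_\kappa|\tilde Z|^2+2\operatorname{Re}\big(\overline{\tilde h}\,T_\kappa\tilde Z\big)+O_{L^q}(q^2\ell_\kappa^{1/2}).$$
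The symbol of $T_\kappa$ is $O(\mathbf 1_{|k|\sim\kappa}\min(1,|\ell_\kappa k\cdot e|^{-1}))$. Its squared $L^2(\mathfrak m)$ norm is thus $O(\kappa^2q^{-4})$.

On $|k|\sim\kappa$, the spectral densities of $\tilde Z$ and $|\tilde Z|^2$ are $O(\kappa^{-2})$ and $O(\kappa^{-2}\log\kappa)$. It follows that
$$\|T_\kappa\tilde Z\|_2\lesssim q^{-2},\qquad\|T_\kappa|\tilde Z|^2\|_2\lesssim q^{-3/2}.$$
Hypercontractivity now gives $\|T_\kappa|\tilde Z+\tilde h|^2\|_q\lesssim1$. Summing over $\kappa$ proves (5.10).

*Step 2: the gradient term.* We use the mass identity
$$\partial_t|f|^2=2\nabla\cdot\operatorname{Im}(\bar f\nabla f)+2\operatorname{Im}\big(\bar f(i\partial_t-\Delta)f\big).$$
Applied to $a^\sharp$, it gives $\|\partial_tP_\kappa V\|_q\lesssim q^2\kappa M$ by (5.8). Also $\|V\|_q\lesssim q^2$. Hence
$$\|\Psi\|_q\lesssim q^6/K,\qquad\|\nabla\Psi\|_q\lesssim q^7,\qquad\|\partial_t\Psi\|_q\lesssim q^7M .$$

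Applied to $f$, the mass identity gives
$$\begin{aligned}2|k_Q|\,\mathbb E[(e\cdot\nabla\Psi)|f|^2]={}&-\frac d{dt}\mathbb E[\Psi|f|^2]+\mathbb E[\partial_t\Psi|f|^2]-2\mathbb E\big[\nabla\Psi\cdot\operatorname{Im}(\bar f(\nabla-ik_Q)f)\big]\\&+2\mathbb E\big[\Psi\operatorname{Im}(\bar f(i\partial_t-\Delta)f)\big].\end{aligned}$$
By Bernstein's inequality, $\|(\nabla-ik_Q)f\|_{p_1}\lesssim M\|f\|_{p_1}$. Average over $I$, use (5.8), and divide by $|k_Q|\gtrsim JM$. We obtain
$$\big|\operatorname{avg}_I\mathbb E[(e\cdot\nabla\Psi)|f|^2]\big|\lesssim\frac{q^7}J\operatorname{avg}_I\|f\|_{p_1}^2+\frac{q^7J}KY^2 .$$
Together with (5.10), this proves (5.9). ∎

**Proposition 5.6.** *We have $\operatorname{avg}_I\big(\|az\|_2^2+\|\tilde az\|_2^2\big)\lesssim(q\log q)\,Y^2$.*

*Proof.* By symmetry it suffices to treat $az$. Frequencies above $J^n$ contribute $O(N^{-1})$ in $L^2$. The rest of the product is
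$$\sum_{j=11}^na_{\le j-2}z_j+\sum_{j=11}^na_jz_{\le j-2}+\sum_{|j-j'|\le1}a_jz_{j'} .$$
In each of the first two sums, the terms have boundedly overlapping spectra.

Lemma 5.5 bounds the mean square of the first sum by $C(q\log q)Y^2$. Lemma 5.4 bounds that of the second by $Cn(\log q)^2Y^2\lesssim(q\log q)Y^2$.

In the third sum, the terms with $j=9$ are controlled by (5.1) and $\|a_9\|_q\lesssim b_q$. For the other terms, Cauchy–Schwarz and Lemma 5.4 give the bound
$$Cn\sum_{j'}\Big((\log q)^2\operatorname{avg}_I\|z_{j'}\|_2^2+q^{-2}Y^2\Big)\lesssim(q\log q)Y^2 .\qquad∎$$

### 5.4. Iteration over scales

The last step adapts the iteration in [B00, BS] to a growth rate of Osgood type.

*Proof of Proposition 5.1.* By (3.3), $\frac d{dt}\|w\|_2^2=2\operatorname{Im}\mathbb E[g\bar w]$. We may replace $w$ by $z$ at a cost $O(N^{-1/4})$. The Wick counterterm in (5.2) is a real multiple of $z$ and makes no contribution. By Lemma 5.3, for $t_0,t\in I$,
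$$\|z(t)\|_2^2\le\|z(t_0)\|_2^2+C\int_I\big(\|az\|_2^2+\|\tilde az\|_2^2\big)dt'+CN^{-\delta}.$$

Take $|I|=c/(q\log q)$ with $c$ small. Proposition 5.6 then allows us to absorb the integral. Write $y_N(t)=\|R_N^0(u-v)(t)\|_2^2$. Iterating over adjacent intervals gives
$$y_N(t)\le C\big(y_N(t_0)+N^{-\delta}\big)\exp\big(C|t-t_0|\log N\log\log N\big).\tag{5.11}$$

Let $N_j=2^{2^j}$. Since $r$ is positive and radially decreasing, $y_N$ increases with $N$. By (5.11) there is $c'>0$ with the following property for all large $j$: if $y_{N_j}(t_0)\le N_j^{-\delta}$, then
$$y_{N_{j-1}}(t)\le y_{N_j}(t)\le N_j^{-\delta/2}=N_{j-1}^{-\delta}\qquad\text{for }|t-t_0|\le c'/j .$$

We have $y_N(0)=0$ for all $N$, and $\sum_j1/j=\infty$. Given $t$ and a large $j_0$, we may thus start from a sufficiently large $j$ and descend to $y_{N_{j_0}}(t)\le N_{j_0}^{-\delta}$. Letting $j_0\to\infty$ and using monotonicity gives $u(t)=v(t)$ almost surely. Continuity in time completes the proof. ∎

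## 6. Global flow and large torus limit

### 6.1. Compactness of homogeneous solutions

**Lemma 6.1.** *Let $(\xi_n,u_n)$ be homogeneous solutions with parameters $(L_n,\varepsilon_n)\to(L,0)$ and a common admissibility constant. Then their laws are tight, and every limit point is a homogeneous solution with parameters $(L,0)$.*

*Proof.* Fix $q$. For large $M$, Lemma 3.3 and (2.5) give
$$\|P_{\le M}(u_n(t)-u_n(t'))\|_q\le C_q(M^{-1}+M^2|t-t'|)\log^2M .$$
Take $M=|t-t'|^{-1/3}$, and use (2.5) for frequencies above $M/2$. For $0<\kappa\le1$ and all $N\ge1$ we obtain
$$\|P_{\le N}(u_n(t)-u_n(t'))\|_q\le C_{q,\kappa}N^\kappa|t-t'|^{\kappa/6}.$$
Since $q$ and $\kappa$ are arbitrary, the Besov embedding and Kolmogorov's criterion give tightness in $C(\mathbb R;\mathcal X)$.

Any limit is homogeneous. At a fixed time, the pairs $(Z_n,h_n)$ representing $u_n(t)$ are tight, and $Z_n$ converges in law to the free field of period $L$. Fatou's lemma shows that the limit is admissible with the same constant.

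It remains to pass to the limit in (1.4). By Lemmas 2.2 and 3.2, we may replace $u_n$ by $P_{\le M}u_n$ and $F(u_n)$ by $P_{\le M}F_N(u_n)$. The error tends to zero in $L^2$, uniformly in $n$, as $N\to\infty$ and then $M\to\infty$. The truncated expressions are continuous functions on $\mathcal X$, and their Wick constants converge as $n\to\infty$.

On an extension of the probability space, realize $\xi_n$ as the periodization of a planar white noise. The law of this planar noise does not depend on $n$. By Lusin's theorem, any fixed measurable function of it converges in law jointly with $(\xi_n,u_n)$, along a further subsequence.

Apply this to the kernels of $S[\phi]$ and $S[\phi']$ with parameters $(L,0)$, viewed in $L^1(\langle y\rangle dy)$. By Proposition 3.1 and dominated convergence, their differences from the kernels with parameters $(L_n,\varepsilon_n)$ tend to zero in probability. Hence (1.4) holds in the limit. ∎

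### 6.2. Proofs of the main results

*Proof of Theorem 1.2.* For $\mu=\mu_{L,\varepsilon}$, the process in Lemma 4.1(i) is admissible by Proposition 4.2. Testing its equation against the smooth kernel of $S[\phi]$ gives (1.4). By Lemma 6.1, every Gibbs state $\mu$ therefore has a homogeneous solution $(\xi,u)$ such that $(\xi,u(t))$ has law $\mu$ for all $t$.

We now use the argument of Yamada and Watanabe. Let $u'$ be a conditionally independent copy of $u$ given $(\xi,u(0))$. For each translation, the conditional law is almost surely covariant, so $(\xi,u,u')$ is homogeneous. Proposition 5.1 gives $u=u'$. The conditional law is thus a Dirac mass, and $u=\Phi^\xi u(0)$ for a Borel map $\Phi$. This map commutes almost everywhere with each translation. This proves (i).

Let $(\xi,v)$ be another homogeneous solution with initial law $\mu$. Then $(\xi,v,\Phi^\xi v(0))$ is homogeneous, and Proposition 5.1 gives (ii).

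Applying (ii) to $u(t'+\cdot)$ gives the group property. Since $(\xi,u(t))$ has law $\mu$, for almost every $\xi$ the measure $\mu^\xi$ is preserved at all rational times. Continuity of the trajectories extends this to all times. ∎

*Proof of Theorem 1.3.* Tightness follows from Proposition 4.2. A diagonal argument shows that the limit points are Gibbs states with parameters $(L,0)$.

Let $u_n$ be the solution with data $(\xi_n,u_{0,n})$, and let $u=\Phi^\xi u_0$. The solutions $u_n$ have a common admissibility constant. By Lemma 6.1, the laws of $(\xi_n,u_n,\xi,u)$ are tight.

Consider a limit point, and denote it by $(\xi',u',\xi,u)$. Since the data converge in probability, $\xi'=\xi$ and $u'(0)=u(0)$. By Lemma 6.1, $(\xi',u')$ is a homogeneous solution. Theorem 1.2(ii) gives
$$u'=\Phi^\xi u(0)=u .$$
Every limit law of $(u_n,u)$ is therefore supported on the diagonal. Hence $u_n\to u$ in probability. ∎
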